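\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{{(N)}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\inner}[2]{\langle#1,#2\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\PB}[2]{\{#1\,,\,#2\}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title{The Weyl law for almost every Berezin-Toeplitz operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

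\maketitle

\tableofcontents

\section{Introduction}

In the semiclassical limit the eigenvalues of a self-adjoint operator are
distributed like the values of its symbol. Whether this survives without
self-adjointness is a basic question about non-normal operators. To fix terms,
let $T^\N$ be a sequence of matrices quantizing a complex function $f$ on a
compact phase space with normalized Liouville measure $\mu$. Let $\nu_N$ be the
probability measure giving equal mass to the eigenvalues of $T^\N$, counted
with multiplicity. We say that the {\em Weyl law} holds if
\begin{equation}\label{weyl}
\int_\bbC\chi\,d\nu_N\longrightarrow\int\chi\circ f\,d\mu
\qquad\text{for every continuous }\chi .
\end{equation}

Following work of Trefethen and Chapman on twisted Toeplitz matrices,
\cite{TC}, Borthwick and Uribe showed in \cite{BU} that a Berezin-Toeplitz
operator has an $O(N^{-\infty})$ pseudomode at each value $f(x_0)$ for which
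\begin{equation}\label{horm}
\PB{\Re f}{\Im f}(x_0)<0 .
\end{equation}
For the spectrum itself they proved (\ref{weyl}) with $\chi$ holomorphic, and
they ended by raising the problem of the trace of the resolvent inside the
image of $f$. Their examples show that the Weyl law can fail completely.

\medskip
Later work has gone in two directions. For analytic symbols in one degree of
freedom the eigenvalues can sometimes be computed, and they lie near curves:
see Rouby \cite{Rou}, R\'eguer \cite{Reg}, and Klopp and Oltman \cite{KO}. On
the other hand, the Weyl law holds after a small random matrix, depending on
$N$, is added to $T^\N$. This phenomenon was found by Hager and by Hager and
Sj\"ostrand, \cite{HS}, for pseudodifferential operators. It was established on
tori by Christiansen and Zworski \cite{CZ} and by Vogel \cite{Vo}, and on
K\"ahler manifolds by Oltman \cite{Ol}. Recently Bertoni, \cite{Be}, obtained it
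on tori with diagonal noise, for symbols even in the momentum. These results
leave open what the spectrum of $T^\N$ itself does for a typical smooth $f$. The
expectation voiced in \cite{CZ} is that for most $f$ it violates the Weyl law.

\medskip
Here we prove that, in the sense of measure, the opposite is true. {\em On every
quantized compact K\"ahler manifold the Weyl law holds for almost every smooth
symbol, with nothing added to the operator.} It holds almost surely in each of a
scale of regularity classes that comes arbitrarily close to the analytic class.
For analytic metrics and symbols it fails whenever the bracket in (\ref{horm})
is not identically zero. For analytic metrics we also find, in every class, the
exact order of the error in (\ref{weyl}) and the exact exponential order of the
best pseudomodes. Finally, any given symbol obeys the Weyl law for almost every
smooth metric.

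The closest precedent we know is the theorem of Bordeaux Montrieux and
Sj\"ostrand, \cite{BS}, on the large eigenvalues of an elliptic differential
operator with one fixed random potential. The difficulty in our setting is that
a change of symbol is local in phase space. For an analytic metric it couples
coherent states at distance $r$ by at most $e^{-cNr^2}$. It therefore resembles
a narrow band matrix, while the pseudomodes of $T^\N$ and of its adjoint, which
it has to connect, are far apart.

We should say what is not done. The positive results hold almost surely and
exhibit no particular symbol. We find the order of the second term in the Weyl
law but not its coefficient, and we do not identify the limit of $\nu_N$ for
analytic symbols.

\subsection{The main results}

Let $X$ be a compact connected K\"ahler manifold of complex dimension $n\geq1$,
and $L\to X$ a holomorphic line bundle with a smooth Hermitian metric $h$ whose
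curvature is the K\"ahler form $\omega$. Let $\mu$ be the probability measure
proportional to $\omega^n$, let $\calH_N$ be the space of holomorphic sections
of $L^{\otimes N}$, and let $\Pi_N$ be the orthogonal projection onto it. The
Berezin-Toeplitz operator with symbol $f$ is
\[
T_f^\N:\calH_N\to\calH_N,\qquad u\mapsto\Pi_N(fu).
\]

Regularity will be measured with a real orthonormal basis $\{\varphi_j\}$ of
$L^2(X,\mu)$ such that $-\Delta\varphi_j=\kappa_j^2\varphi_j$, $\kappa_j\geq0$.
A {\em decay rate} is a continuous, increasing, concave function
$\gamma:[0,\infty)\to[0,\infty)$ with $\gamma(k)/\log k\to\infty$. We write
$f\in C^\gamma$ if $\inner{f}{\varphi_j}=O(e^{-c\gamma(\kappa_j)})$ for some
$c>0$. Such functions are smooth. The class $C^\gamma$ almost surely contains
the random function
\[
g_\gamma=\sum_j e^{-\gamma(\kappa_j)}\,\xi_j\,\varphi_j ,
\]
where the $\xi_j$ are independent standard real Gaussians. Define $K_N>0$ by
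\begin{equation}\label{KN}
K_N^2=N\gamma(K_N).
\end{equation}
Here are four examples; the descriptions of the classes are for real analytic
$h$.
\[
\begin{array}{l|l|l}
\gamma(k) & C^\gamma & \text{order of }K_N\\ \hline
\log^2(e+k) & \text{contains all Gevrey classes} & \sqrt N\log N\\
k^{1/s},\ s>1 & \text{Gevrey of order }s & N^{s/(2s-1)}\\
k/\log(e+k) & \text{quasi-analytic} & N/\log N\\
k & \text{real analytic} & N
\end{array}
\]
Put $\Lambda_N=K_N$ if $h$ is real analytic, and $\Lambda_N=\sqrt{N\gamma(N)}$
otherwise. In both cases $\Lambda_N=o(N)$ if and only if $\gamma(k)=o(k)$.

\begin{theorem}\label{I}
Let $f_0:X\to\bbC$ be Lipschitz, let $\gamma$ be a decay rate, and put
$f=f_0+g_\gamma$. Almost surely the following hold.

\noindent{\bf 1.} The eigenvalue distribution $\nu_N$ of $T_f^\N$ satisfies
\begin{equation}\label{rate}
\sup_{\norm{\chi}_{C^2}\leq1}\,
\Bigl|\int_\bbC\chi\,d\nu_N-\int_X\chi\circ f\,d\mu\Bigr|=O(\Lambda_N/N).
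\end{equation}
In particular the Weyl law holds if $\gamma(k)=o(k)$.

\noindent{\bf 2.} For almost every $\lambda\in\bbC$, and all sufficiently large
$N$,
\[
\norm{(T_f^\N-\lambda I)^{-1}}\leq e^{C\Lambda_N},
\]
where $C$ depends only on $(X,L,h)$ and $\gamma$.
\end{theorem}

The symbol $f$ is chosen once and does not depend on $N$, and only its real part
is random. Since $f_0$ is arbitrary, every translate of the set of smooth
symbols violating the Weyl law is a null set for the law of $g_\gamma$,
$\gamma(k)=o(k)$. Thus the Weyl law holds for almost every $f\in C^\infty(X)$ in
the sense of Hunt, Sauer and Yorke, \cite{HSY}. The proof allows one to add to
$T_f^\N$ any deterministic matrices of norm $O(1/N)$, so symbols with lower
order terms are covered.

The next result is deterministic, and shows that both estimates are optimal.

\begin{theorem}\label{II}
Let $h$ be real analytic, let $f\in C^\gamma$, and assume that
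$\PB{\Re f}{\Im f}$ is not identically zero.

\noindent{\bf 1.} There is $c>0$ such that for all large $N$
\[
\int_X|f|^2\,d\mu-\int_\bbC|z|^2\,d\nu_N\geq c\,K_N/N .
\]
In particular, if $f$ is real analytic the Weyl law fails along every
subsequence.

\noindent{\bf 2.} Let $\lambda$ be a regular value of $f$, and assume that the
bracket is non-zero at some point of $f^{-1}(\lambda)$. Then there is $c>0$ such
that for all large $N$
\[
\inf_{u\in\calH_N\setminus\{0\}}\frac{\norm{(T_f^\N-\lambda I)u}}{\norm{u}}
\leq e^{-cK_N}.
\]
\end{theorem}

If $\Im f_0$ is smooth and not constant, the bracket of $f_0+g_\gamma$ at a point
where $d\,\Im f_0\neq0$ is a non-degenerate Gaussian. With Sard's theorem we
obtain:

\begin{corollary}
Let $h$ be real analytic, let $f_0\in C^\gamma$ have non-constant imaginary part,
and put $f=f_0+g_\gamma$. Almost surely, the left side of (\ref{rate}) is of
exact order $K_N/N$, the Weyl law holds if and only if $\gamma(k)=o(k)$, and
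\[
\log\norm{(T_f^\N-\lambda I)^{-1}}\asymp K_N
\]
for almost every value $\lambda=f(x_0)$ satisfying (\ref{horm}).
\end{corollary}

Instead of varying the symbol one can vary the quantization.

\begin{theorem}\label{III}
Let $f:X\to\bbC$ be any Lipschitz function. Let $\psi=\psi_0+g_\gamma$, where
$\psi_0$ is smooth and real and $\gamma(k)=\log^2(e+k)$. Almost surely on the
event that $he^{-\psi}$ has positive curvature, the Berezin-Toeplitz operators
with symbol $f$ for the metric $he^{-\psi}$ obey the Weyl law for the Liouville
measure of that metric. The error, measured as in (\ref{rate}), is
$O(N^{-1/2}\log N)$.
\end{theorem}

Theorem \ref{II} is proved by the complex deformations of phase space of Melin
and Sj\"ostrand. For $\gamma(k)=k$ it is a Toeplitz counterpart of their
determinant bound, \cite{MS}, and of the analytic pseudomodes of \cite{DSZ}. The
exponent $s/(2s-1)$ also occurs in the Bergman kernel estimates of Hezari and Xu
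for Gevrey metrics, \cite{HX}. The main new point is the upper bound on the
resolvent behind Theorems \ref{I} and \ref{III}. It comes from a deterministic
statement, Theorem \ref{Key}: if an operator has a sufficiently good pseudomode,
then a small change of its {\em symbol} creates a true eigenvector.

The tools are collected in \S2 and the theorems are proved in \S3. Examples are
given in \S4 and complements in \S5. Two estimates for analytic metrics are
proved in the Appendix.

\section{Preliminaries}

\subsection{Setup and strategy}

Throughout, $N$ is large, we write $T_a$ for $T_a^\N$, and $C,c$ denote positive
constants independent of $N$. In a local holomorphic frame $h=e^{-\Phi}$ and
$\omega=i\partial\bar\partial\Phi$. For $u,s\in\calH_N$ we write $u\bar s$ for
their pointwise Hermitian product, a function on $X$, and $|u|^2=u\bar u$. A
choice of unit vector in the fiber at $x$ defines the coherent state
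$e_x\in\calH_N$ by $u(x)=\inner{u}{e_x}$. Then
\[
T_a=\int_X a(x)\,\inner{\cdot}{e_x}\,e_x\,d\mu(x),\qquad
\inner{T_au}{s}=\int_X a\,u\bar s\,d\mu .
\]
Put $d_N=\dim\calH_N\asymp N^n$ and $b_N(x)=\norm{e_x}^2$. Thus
$b_N=\sum|u_j|^2$ for every orthonormal basis $\{u_j\}$. We use the standard
estimates
\begin{equation}\label{berg}
b_N=d_N\bigl(1+O(1/N)\bigr),\qquad
|\inner{e_x}{e_y}|\leq CN^ne^{-c\sqrt N\,d(x,y)},
\end{equation}
which are uniform over compact families of positively curved smooth metrics
(see \cite{MM1}, \cite{MM2}). They give
$\norm{u}\leq\norm{u}_\infty\leq\sqrt{2d_N}\,\norm{u}$. For Lipschitz $a$ they
also give
\begin{equation}\label{hank}
\norm{(I-\Pi_N)(au)}\leq\frac{C\Lip(a)}{\sqrt N}\norm{u},\qquad
\norm{(a-a(x))e_x}\leq\frac{C\Lip(a)}{\sqrt N}\norm{e_x},
\end{equation}
the first by Schur's test applied to $[\Pi_N,a]$.

Let $P_t=e^{t\Delta}$. For all $t>0$ its kernel satisfies
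\begin{equation}\label{gauss}
P_t(x,y)\leq C(1+t^{-n})\,e^{-d(x,y)^2/5t},
\end{equation}
so that $P_t(d(x,\cdot)^2)(y)\leq C(t+d(x,y)^2)$. We also have the Harnack
inequality
\begin{equation}\label{harn}
P_tv(y)\leq C\,P_{2t}v(x)\qquad\text{if }v\geq0\text{ and }d(x,y)^2\leq t .
\end{equation}
For $t\leq1$ these are in \cite{LY}. For $t\geq1$ the kernel lies between two
positive constants. Finally, let $w=\frac12\log\sum|u_j|^2$, with the
$u_j\in\calH_N$ not all zero. Then $i\partial\bar\partial w\geq-N\omega/2$, so
$\Delta w\geq-CN$, and therefore
\begin{equation}\label{sub}
w\leq P_tw+CNt .
\end{equation}

\medskip
The strategy is as follows. On average over $\lambda$, the operator
$B=T_f-\lambda I$ has only $O(N^{n-1})$ very small singular values. Hence the
Weyl law follows from a bound $\norm{B^{-1}}\leq e^{o(N)}$. A random symbol is
unlikely to be very near one for which $B$ is singular. Given this, a nonlinear
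Perron-Frobenius argument produces a weight $w$ on $X$ with respect to which
$B^{-1}$ is not large. Counting quantum states on the level sets of $w$, and
applying the isoperimetric inequality on $X$, we then bound the oscillation of
$w$.

Three earlier ideas from matrix analysis enter here. Distances to singularity
were estimated through volumes of tubes by Demmel, \cite{Dem}. The componentwise
distance to singularity was compared with a Perron root by Rump, \cite{Ru}.
Expansion properties of the noise were used to bound least singular values by
Rudelson and Zeitouni, \cite{RZ}.

\subsection{Weights attached to a positive operator}

Let $M\geq1$. To a non-zero operator $Q\geq0$ on $\calH_N$ we attach the
functions
\begin{equation}\label{weights}
\begin{gathered}
w(x)=\tfrac12\log\inner{Qe_x}{e_x},\qquad
w^*(x)=\max_{y\in X}\bigl(w(y)-2MNd(x,y)^2\bigr),\\
\tilde w=w-(w^*-w)/M .
\end{gathered}
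\end{equation}
Thus $\tilde w$ is $w$ lowered at the points near which $w$ grows quickly. The
next lemma says that a section cannot profit from this lowering near a point
where it is not too small.

\begin{lemma}\label{Recover}
There are $M\geq1$ and $C$, depending only on $(X,L,h)$, with the following
property. Let $Q>0$ and $\tau\geq\log N$. Let $s\in\calH_N$ and $x\in X$ satisfy
$|s(x)|\geq e^{-\tau}\norm{s}_\infty$. Then
\[
\int_X|s|^2e^{2\tilde w}\,d\mu\geq e^{2w(x')-C\tau}\,\norm{s}^2
\qquad\text{whenever }Nd(x,x')^2\leq\tau .
\]
\end{lemma}

\begin{proof}
Normalize $\norm{s}_\infty=1$, so that $\norm{s}\leq1$. Let $y$ maximize
$w-MNd(x,\cdot)^2$, and let $W$ be the maximum. Then $W\geq w(x')-M\tau$. From
$w\leq W+MNd(x,\cdot)^2$ and the triangle inequality we get
$w^*\leq W+2MNd(x,\cdot)^2$.

Put $t=\tau/N+d(x,y)^2$. The constants in the next two displays do not depend on
$M$. We have $P_tw^*(y)\leq w(y)+CMNt$, and (\ref{sub}) applies to $w$. Hence
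\[
P_t\tilde w(y)=(1+M^{-1})P_tw(y)-M^{-1}P_tw^*(y)\geq w(y)-CNt .
\]
The function $-\log|s|$ is non-negative, so by (\ref{harn}) and (\ref{sub})
\[
P_t(-\log|s|)(y)\leq CP_{2t}(-\log|s|)(x)\leq C(\tau+Nt)\leq CNt .
\]
Therefore, with $C_0\geq1$ independent of $M$,
\[
P_t(\tilde w+\log|s|)(y)\geq w(y)-C_0Nt=W+(M-C_0)Nd(x,y)^2-C_0\tau .
\]
Take $M=C_0$. The lemma follows from Jensen's inequality and the bound
$P_t(y,\cdot)\leq CN^n$.
\end{proof}

This value of $M$ is fixed from now on.

\subsection{Rich spaces of symbols}

Let $\calG$ be a complex Hilbert space continuously included in $L^2(X)$, and put
\[
\norm{q}_*=\sup\Bigl\{\Bigl|\int_X gq\,d\mu\Bigr|\;;\;\norm{g}_\calG\leq1\Bigr\}.
\]
For fixed $u$, the compact convex set $\{T_gu\,;\,\norm{g}_\calG\leq1\}$ has
support function $s\mapsto\norm{u\bar s}_*$. Consequently, for $v\in\calH_N$,
\begin{equation}\label{dual}
\forall s\ \ |\inner{v}{s}|\leq A\norm{u\bar s}_*
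\quad\Longrightarrow\quad
v=T_gu\ \text{for some $g$ with }\norm{g}_\calG\leq A .
\end{equation}

\begin{definition}
The space $\calG$ is {\em $\tau$-rich} at level $N$ if, whenever $u\in\calH_N$,
$x\in X$ and $a\geq0$ satisfy
\begin{equation}\label{tame}
\forall y\in X\qquad|u(y)|\leq|u(x)|\,e^{a+2MNd(x,y)^2},
\end{equation}
one has $|u(x)|\,|s(x)|\leq e^{\tau+a/M}\norm{u\bar s}_*$ for all $s\in\calH_N$.
\end{definition}

By (\ref{dual}), this means that a symbol of controlled size maps $u$ to the
coherent state at $x$. To find rich spaces we need an inequality of Bernstein
type.

\begin{lemma}\label{Bern}
If $u,s\in\calH_N$ and $q=u\bar s$, then
$\norm{dq}_\infty\leq CN\norm{q}_\infty$.
\end{lemma}

\begin{proof}
We may assume $\norm{q}_\infty=1$. Apply (\ref{sub}) with $t=1$ to
$\log(|u|/\norm{u}_\infty)\leq0$ at a maximum point. Since $P_1(x,y)\geq c$, we
get $\log\norm{u}_\infty\leq\int\log|u|\,d\mu+CN$. The same holds for $s$, so
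$\norm{u}_\infty\norm{s}_\infty\leq e^{CN}$.

Work in one of finitely many charts, where $u$ and $s$ are holomorphic
functions. For a point $x$ and a unit vector $v$, the function
\[
F(\zeta)=u(x+\zeta v)\,\overline{s(x+\bar\zeta v)}\,
\exp\bigl(-N\Phi(x)-N\zeta\,d\Phi_x(v)-C_1N\zeta^2\bigr)
\]
is holomorphic and bounded by $e^{CN}$ on a fixed disc $|\zeta|\leq r_0$. If
$C_1$ is large, then $|F|\leq1$ for real $\zeta$, by Taylor's formula for $\Phi$.
The two-constants theorem on the half-discs gives
$|F(\zeta)|\leq e^{CN|\Im\zeta|}$ for $|\zeta|\leq r_0/2$. Cauchy's estimate on
$|\zeta|=1/N$ now gives $|dq_x(v)|=|F'(0)|\leq CN$.
\end{proof}

Let $\calG_\gamma$ be the Hilbert space with orthonormal basis
$\{e^{-\gamma(\kappa_j)}\varphi_j\}$. For it,
$\norm{q}_*^2=\sum e^{-2\gamma(\kappa_j)}|\inner{q}{\varphi_j}|^2$.

\begin{proposition}\label{Rich}
For large $N$:
\begin{itemize}
\item[(a)] $L^2(X)$ is $C\log N$-rich.
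\item[(b)] $\calG_\gamma$ is $C\gamma(N)$-rich. In fact
$\norm{u\bar s}_\infty\leq e^{C\gamma(N)}\norm{u\bar s}_*$ for all
$u,s\in\calH_N$.
\item[(c)] If $h$ is real analytic, $\calG_\gamma$ is $C\gamma(K_N)$-rich.
\end{itemize}
\end{proposition}

\begin{proof}
Let $q=u\bar s$. By Lemma \ref{Bern}, $|q|\geq\frac12\norm{q}_\infty$ on a ball
of radius $c/N$. This gives (a).

For (b), let $\chi_0\in C_0^\infty(-1,1)$ be equal to one near zero. The operator
$\chi_0(-\Delta/k^2)$ fixes constants. It is a semiclassical pseudodifferential
operator, so its kernel is $O(k^{2n}(1+kd(x,y))^{-2n-2})$. Hence
$\norm{q-\chi_0(-\Delta/k^2)q}_\infty\leq C\norm{dq}_\infty/k$. Take $k=C_2N$
with $C_2$ large. Lemma \ref{Bern} and the bound
$\sum_{\kappa_j\leq k}\varphi_j^2\leq Ck^{2n}$ give
\[
\norm{q}_\infty\leq2\norm{\chi_0(-\Delta/k^2)q}_\infty
\leq Ck^ne^{\gamma(k)}\norm{q}_* .
\]
By concavity $\gamma(k)\leq C_2\gamma(N)$, and (b) follows. Part (c) is proved in
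the Appendix. It is needed only to obtain the sharp rates.
\end{proof}

\section{Proofs}

\subsection{From pseudomodes to eigenvectors}

\begin{theorem}\label{Key}
There are $C$ and $N_0$, depending only on $(X,L,h)$, with the following
property. Let $N\geq N_0$ and $\tau\geq\log N$, and let $\calG$ be $\tau$-rich at
level $N$. Let $B$ be any operator on $\calH_N$ with $\norm{B}\leq e^\tau$. If
$B+T_g$ is invertible for all $g$ with $\norm{g}_\calG\leq e^{-\tau}$, then
\[
\norm{B^{-1}}\leq\exp\bigl(C\tau+C\sqrt{N\tau}\,\bigr).
\]
\end{theorem}

\begin{proof}
The hypotheses persist when $\tau$ is increased, so we may assume
$\tau\geq4n\log N$. Put $R=B^{-1}$ and $\ell=\sqrt{\tau/N}$.

\smallskip\noindent{\em Step 1: the weight.}
For $Q\geq0$ of trace one, let $S_Q$ be the Toeplitz operator with symbol
$e^{2\tilde w}$, in the notation (\ref{weights}). The symbol equals
$(e^{2w})^{1+1/M}(e^{2w^*})^{-1/M}$, and $e^{2w^*}>0$, so it is continuous in
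$(Q,x)$. It is positive on a non-empty open set, so $S_Q>0$. By Brouwer's theorem
the map $Q\mapsto RS_QR^*/\tr(RS_QR^*)$ has a fixed point. We thus have $Q>0$ of
trace one, $S=S_Q$ and $\rho>0$ with
\begin{equation}\label{fix}
RSR^*=\rho\,Q .
\end{equation}

\smallskip\noindent{\em Step 2: $\rho\leq e^{C\tau}$.}
By Carath\'eodory's theorem in the space of Hermitian matrices,
\[
S=\sum_{i=1}^m c_i\,e^{2\tilde w(x_i)}\inner{\cdot}{e_{x_i}}\,e_{x_i},
\qquad m\leq d_N^2+1,\quad0<c_i\leq1 .
\]
For $\zeta\in\bbC^m$ put
\[
v=\sum_i\sqrt{c_i}\,e^{\tilde w(x_i)}\zeta_i\,e_{x_i},\qquad u=\rho^{-1/2}Rv .
\]
By (\ref{fix}), $u(y)$ is a linear form in $\zeta$ of norm $e^{w(y)}$, for each
$y$. Let $\zeta$ be a standard complex Gaussian vector. The event
$|\zeta|>2\sqrt m$ has probability at most $1/4$. Each event
$|u(x_i)|<e^{w(x_i)}/(2\sqrt m)$ has probability at most $1/(4m)$. We can
therefore fix $\zeta$ so that
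\[
|u|\leq2\sqrt m\,e^{w}\ \text{on }X,\qquad
|u(x_i)|\geq\frac{e^{w(x_i)}}{2\sqrt m}\ \text{for all }i .
\]
Then (\ref{tame}) holds at $x_i$ with $a=\log(4m)+w^*(x_i)-w(x_i)$. Richness
gives, for every $s\in\calH_N$,
\[
e^{\tilde w(x_i)}|s(x_i)|\leq8m^{3/2}e^\tau\norm{u\bar s}_*,
\qquad\text{hence}\qquad
|\inner{v}{s}|\leq8m^{5/2}e^\tau\norm{u\bar s}_* .
\]
By (\ref{dual}), $v=T_gu$ with $\norm{g}_\calG\leq e^{C\tau}$. Then
$(B-\rho^{-1/2}T_g)u=0$ and $u\neq0$. The hypothesis forces
$\rho^{-1/2}\norm{g}_\calG>e^{-\tau}$, which is the claim.

\smallskip\noindent{\em Step 3: counting states.}
Let $\beta$ be the probability measure $d_N^{-1}b_N\,\mu$. Let
$E_t=\{w\geq t\}$, and write $E^r$ for the closed $r$-neighborhood of a set $E$.
For $A\geq0$, let $\#(A,t)$ be the number of eigenvalues of $A$ that are at least
$e^{2t}$.

Let $s$ be a unit eigenvector of $S$ with eigenvalue less than $e^{2t-C\tau}$.
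Lemma \ref{Recover} shows that
$|s|^2\leq e^{-2\tau}\norm{s}_\infty^2\leq2d_Ne^{-2\tau}$ on $E_t^\ell$. Summing
$\int_{E_t^\ell}|s|^2d\mu$ over an orthonormal eigenbasis of $S$, we get
\[
d_N\,\beta(E_t^\ell)\leq\#(S,t-C\tau)+2d_N^2e^{-2\tau}.
\]
Next, $S=\rho BQB^*$ and $\rho\norm{B}^2\leq e^{C\tau}$. By the min-max principle
\[
\#(S,t)\leq\#(Q,t-C\tau).
\]
Finally, let $u_j$ be the orthonormal eigenvectors of $Q$ with eigenvalues at
least $e^{2t}$. Then $\sum|u_j|^2\leq\min(b_N,e^{2w-2t})$. Integrating,
\[
\#(Q,t)\leq d_N\,\beta(E_{t-\tau})+e^{-2\tau}.
\]
The three inequalities hold for all real $t$, and together they give
\begin{equation}\label{expand}
\beta(E_t^\ell)\leq\beta(E_{t-C_3\tau})+e^{-\tau}.
\end{equation}

\smallskip\noindent{\em Step 4: isoperimetry.}
The function
\[
J(y)=\int_0^y\min(r,1-r)^{-1+\frac1{2n}}\,dr
\]
is increasing, bounded, and H\"older of exponent $\frac1{2n}$ on $[0,1]$. Let $E$
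be closed and non-empty, with $E^\ell\neq X$, and put $y(r)=\beta(E^r)$. Then
$0<y(r)<1$ for $0<r\leq\ell$. The density of $\beta$ lies between $1/2$ and $2$.
So the coarea formula and the isoperimetric inequality on $X$ give
$y'\geq c\min(y,1-y)^{1-\frac1{2n}}$ almost everywhere. Hence
$J(\beta(E^\ell))\geq J(\beta(E))+c\ell$. Since $e^{-\tau/2n}\leq N^{-2}$ and
$\ell\geq N^{-1/2}$, (\ref{expand}) yields
\[
J\bigl(\beta(E_{t-C_3\tau})\bigr)\geq J\bigl(\beta(E_t)\bigr)+c\ell/2
\qquad\text{if }E_t\neq\emptyset\text{ and }E_t^\ell\neq X .
\]
The set $E_0$ is not empty, because $\int e^{2w}d\mu=\tr Q=1$. Starting from
$t=0$, the last inequality can be iterated at most $C/\ell$ times. So
$E_t^\ell=X$ for some $t\geq-C\tau/\ell=-C\sqrt{N\tau}$.

For this $t$, apply Lemma \ref{Recover} to an arbitrary $s$ at a maximum point of
$|s|$. It gives $S\geq e^{2t-C\tau}I$. By (\ref{fix}),
$e^{2t-C\tau}RR^*\leq\rho Q\leq e^{C\tau}I$, and the theorem follows.
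\end{proof}

\subsection{Proof of Theorem \ref{I}}\label{PfI}

We need two more facts. The first is an estimate for the Gaussian measure of a
tube.

\begin{lemma}\label{Tube}
Let $F\not\equiv0$ be a polynomial of degree at most $d$ on $\bbC^m$, and let
$\eta$ be a standard Gaussian vector in $\bbR^m$. The probability that $F$ has a
complex zero within distance $\epsilon$ of $\eta$ is at most
$Cd^3\sqrt m\,\epsilon$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
We use the inequality of Carbery and Wright, \cite[Theorem 8]{CW}: if $p$ is a
non-zero polynomial of degree $k\geq1$ and $\theta$ is a standard Gaussian
vector, then $|p(\theta)|\leq\alpha^k\norm{p}_{L^2}$ with probability at most
$Ck\alpha$.

Fix $\eta$ with $F(\eta)\neq0$, and suppose that $F(\eta+v_0)=0$ with
$|v_0|\leq\epsilon$. Expand $F(\eta+v)/F(\eta)=1+\sum_{k=1}^dF_k(v)$ into
homogeneous parts. For some $k$ we have $|F_k(v_0)|\geq2^{-k}$. Write
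$F_k=\sum c_\alpha v^\alpha$. Projecting on the Hermite polynomials of degree
$k$, and then using the Cauchy-Schwarz inequality, we get
\[
\norm{F_k}_{L^2}^2\geq\sum\alpha!\,|c_\alpha|^2
\geq|F_k(v_0)|^2/|v_0|^{2k}\geq(2\epsilon)^{-2k}.
\]
Let $\theta$ be an independent copy of $\eta$. With probability at least $1/2$ in
$\theta$, we have both $|F_k(\theta)|\geq(Cd\epsilon)^{-k}$ and
$|\theta|\leq2\sqrt m$. Now $F_k(\theta)$ is the $k$-th coefficient of the
polynomial $F(\eta+z\theta)/F(\eta)=\prod(1-z/z_i)$, so
$|F_k(\theta)|\leq(d/\min|z_i|)^k$. Thus, with conditional probability at least
$1/2$, the line $\eta+\bbC\theta$ contains a zero of $F$ within distance
$r=Cd^2\sqrt m\,\epsilon$ of $\eta$.

On the other hand, condition on $\theta$ and on the component of $\eta$
orthogonal to $\theta$. Almost surely the line contains at most $d$ zeros, and
the position of $\eta$ on it is a standard real Gaussian. So the last event has
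total probability at most $dr$. The probability in the statement is therefore at
most $2dr$.
\end{proof}

The second fact passes from the resolvent to the spectrum, by the usual route of
logarithmic potentials.

\begin{proposition}\label{Pot}
Let $f$ be Lipschitz and $T=T_f+O(1/N)$. Put
\[
U_N(\lambda)=\frac1{d_N}\log|\det(T-\lambda I)|,\qquad
U(\lambda)=\int_X\log|f-\lambda|\,d\mu .
\]
Let $D=\{|\lambda|\leq\norm{f}_\infty+1\}$ and $\Lambda\geq\log N$.
\begin{itemize}
\item[(a)] If $\norm{(T-\lambda I)^{-1}}\leq e^\Lambda$ for all $\lambda\in D$
outside a set of area $N^{-2}$, then $\norm{U_N-U}_{L^1(D)}\leq C\Lambda/N$.
\item[(b)] If $f$ is smooth, $\lambda\in D$ is a fixed regular value, and
$\norm{(T-\lambda I)^{-1}}\leq e^\Lambda$, then
$U_N(\lambda)\geq U(\lambda)-C\Lambda/N$.
\end{itemize}
The constants do not depend on $\Lambda$.
\end{proposition}

\begin{proof}
Let $\lambda\in D$ satisfy the resolvent bound. Let $\sigma_j\geq e^{-\Lambda}$
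be the singular values of $T-\lambda I$, and $u_j$ corresponding orthonormal
right singular vectors. By (\ref{hank}),
\[
\int_X|f-\lambda|^2|u_j|^2d\mu
=\norm{(T_f-\lambda I)u_j}^2+\norm{(I-\Pi_N)(fu_j)}^2\leq\sigma_j^2+\alpha,
\]
where $\alpha=C/N$. The function
\[
\Psi(y)=\log y-\frac{3\alpha}{y+\alpha}-\frac{27\Lambda\alpha^2}{(y+\alpha)^2}
\]
is increasing and concave. Moreover $\log\sigma_j^2\geq\Psi(\sigma_j^2+\alpha)$.
Indeed, $\log(1+\alpha/\sigma_j^2)$ is at most $3\alpha/(\sigma_j^2+2\alpha)$ if
$\sigma_j^2\geq\alpha$, and at most $3\Lambda$ otherwise. By Jensen's inequality,
$\log\sigma_j^2\geq\int\Psi(|f-\lambda|^2)|u_j|^2d\mu$. Sum over $j$ and use
(\ref{berg}). With $r=|f-\lambda|$ this gives
\[
U(\lambda)-U_N(\lambda)\leq\frac CN\int_X
\Bigl(|\log r|+\frac{N}{1+Nr^2}+\frac{\Lambda N}{(1+Nr^2)^2}\Bigr)d\mu .
\]
As a radial function on a bounded region of the plane, the integrand has integral
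$O(\log N+\Lambda)$. Near a regular value $f_*\mu$ has a bounded density, so (b)
follows.

For (a), integrate over the $\lambda$ that satisfy the resolvent bound. The
remaining $\lambda$ contribute $O(1/N)$, because $U$ and $U_N$ are bounded in
$L^2(D)$. Thus $\int_D(U-U_N)_+\leq C\Lambda/N$. For $z\in D$, the integral of
$\log|z-\lambda|$ over $\lambda\in D$ is $\frac\pi2|z|^2$ plus a constant. Hence
\[
\int_D(U-U_N)=\frac\pi2\Bigl(\int_X|f|^2d\mu-\int_\bbC|z|^2d\nu_N\Bigr)
\geq-\frac CN ,
\]
by Schur's inequality $d_N\int|z|^2d\nu_N\leq\tr T^*T$ and (\ref{berg}). The two
estimates give (a).
\end{proof}

We can now prove Theorem \ref{I}. By Proposition \ref{Rich}, $\calG_\gamma$ is
$\tau$-rich with $\tau=C\Lambda_N^2/N$. Note that $\tau/\log N\to\infty$ and
$\tau=O(N)$.

In the space of real elements of $\calG_\gamma$, let $g_1,\dots,g_m$ be an
orthonormal basis of the orthogonal complement of the kernel of $g\mapsto T_g$.
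Then $m\leq2d_N^2$, and $T_{g_\gamma}=\sum\eta_iT_{g_i}$ with $\eta$ a standard
Gaussian vector in $\bbR^m$. Also, for each complex $g\in\calG_\gamma$ there is
$v\in\bbC^m$ with $T_g=\sum v_iT_{g_i}$ and $|v|\leq\norm{g}_{\calG_\gamma}$. The
polynomial
\[
F_\lambda(v)=\det\Bigl(T_{f_0}-\lambda I+\sum v_iT_{g_i}\Bigr)
\]
has degree at most $d_N$. It is not identically zero, since $\calG_\gamma$
contains the constants.

Fix a disc of integer radius centered at the origin. Let $Z_N$ be the set of
$\lambda$ in it for which $F_\lambda$ has a zero within $e^{-\tau}$ of $\eta$. By
Lemma \ref{Tube} and Fubini's theorem, the expected area of $Z_N$ is
$O(N^{-\infty})$. Hence almost surely, for all such discs,
\[
\sum_NN^2\operatorname{area}(Z_N)<\infty .
\]
If $N$ is large and $\lambda$ is a point of the disc outside $Z_N$, Theorem
\ref{Key} applies to $B=T_f-\lambda I$. It gives
$\norm{B^{-1}}\leq e^{C\Lambda_N}$. Almost every $\lambda$ lies in only finitely
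many $Z_N$, which proves Part 2.

For large $N$ the area of $Z_N$ is at most $N^{-2}$. Proposition \ref{Pot} then
gives $\norm{U_N-U}_{L^1(D)}=O(\Lambda_N/N)$. The measure $2\pi(\nu_N-f_*\mu)$ is
the Laplacian of $U_N-U$, and it is supported in a fixed compact subset of the
interior of $D$. This proves Part 1. \qed

\subsection{Proof of Theorem \ref{II}}

The spectrum of $T_f$ does not depend on the inner product on $\calH_N$, and we
exploit this by changing it. Let $\phi$ be a real smooth function. For small $t$
let $\mu_t$ and $\norm{\cdot}_t$ be the Liouville measure and the $L^2$ norm of
the metric $he^{-t\phi}$. Let $(\Phi^{j\bar k})$ be the inverse of
$(\partial_j\partial_{\bar k}\Phi)$, and put, with the summation convention,
\[
f_t=f+t\,\Phi^{j\bar k}\,\partial_j\phi\,\partial_{\bar k}f .
\]
In the following statement, proved in the Appendix, $T_f$ is still the operator
defined by the original metric.

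\begin{proposition}\label{Def}
Let $h$ be real analytic and $f\in C^\gamma$. There are $C,\epsilon_0>0$ such
that, for large $N$, $0\leq t\leq\epsilon_0K_N/N$ and $u\in\calH_N$,
\[
\norm{T_fu-f_tu}_t\leq C\,(t^2+N^{-1/2})\,\norm{u}_t .
\]
\end{proposition}

The real function
\[
\varpi=\Phi^{j\bar k}\bigl(\partial_jf\,\partial_{\bar k}\bar f
-\partial_j\bar f\,\partial_{\bar k}f\bigr)
\]
is a non-zero constant multiple of $\PB{\Re f}{\Im f}$. We have
$\mu_t=(1+t\,\Phi^{j\bar k}\partial_j\partial_{\bar k}\phi+O(t^2))\mu$. For real
$\chi\in C^\infty(\bbC)$, two integrations by parts give
\begin{equation}\label{var}
\begin{split}
\frac{d}{dt}\Big|_{t=0}\int_X\chi(f_t)\,d\mu_t
&=\Re\int_X\Phi^{j\bar k}\partial_j\phi\,
\bigl(\chi_z(f)\,\partial_{\bar k}f-\chi_{\bar z}(f)\,\partial_{\bar k}\bar f\bigr)d\mu\\
&=\int_X\phi\,\varpi\,\chi_{z\bar z}(f)\,d\mu .
\end{split}
\end{equation}
Choose $\phi=-\varpi$ and $t=\epsilon K_N/N$, where $\epsilon\leq\epsilon_0$ is a
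small constant. Put $\delta=t^2+N^{-1/2}$. Since $K_N=O(N)$ and
$K_N/\sqrt N\to\infty$,
\begin{equation}\label{small}
\delta\leq(C\epsilon+o(1))\,t .
\end{equation}

Let $\{u_j\}$ be an orthonormal basis for $\norm{\cdot}_t$. Apply Schur's
inequality in this norm, then Proposition \ref{Def} and (\ref{berg}), and finally
(\ref{var}) with $\chi=|z|^2$:
\[
\begin{split}
\int_\bbC|z|^2d\nu_N\leq\frac1{d_N}\sum_j\norm{T_fu_j}_t^2
&\leq\int_X|f_t|^2d\mu_t+C\delta\\
&\leq\int_X|f|^2d\mu-t\int_X\varpi^2d\mu+C\delta .
\end{split}
\]
By (\ref{small}), Part 1 follows if $\epsilon$ is small.

For Part 2 we may assume that $B=T_f-\lambda I$ is invertible. In this paragraph
adjoints and coherent states refer to $\norm{\cdot}_t$. By the concavity of the
logarithm,
\[
2d_NU_N(\lambda)=\tr\log B^*B\leq
\int_X\norm{e_x}_t^2\,\log\frac{\norm{Be_x}_t^2}{\norm{e_x}_t^2}\,d\mu_t(x).
\]
Proposition \ref{Def} and (\ref{hank}) give
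$\norm{Be_x}_t\leq(|f_t(x)-\lambda|+C\delta)\norm{e_x}_t$. Since $\lambda$ is a
regular value, $(f_t)_*\mu_t$ has a density near $\lambda$ which is smooth in
$(t,z)$ for small $t$. In particular $\int|f_t-\lambda|^{-1}d\mu_t\leq C$, and so
\[
U_N(\lambda)\leq V(t)+C\delta,\qquad V(t):=\int_X\log|f_t-\lambda|\,d\mu_t .
\]
For the same reason $V$ is smooth, and (\ref{var}) extends by mollification to
$\chi=\log|z-\lambda|$. Thus $V'(0)$ is $-\pi/2$ times the density of
$f_*(\varpi^2\mu)$ at $\lambda$. This density is positive by hypothesis. For
small $\epsilon$, (\ref{small}) gives
\[
U_N(\lambda)\leq U(\lambda)-c_1K_N/N .
\]
By Proposition \ref{Pot}(b), this is incompatible with
$\norm{B^{-1}}\leq e^{cK_N}$ when $c$ is small. \qed

\subsection{Proof of Theorem \ref{III}}

The idea is that, at a fixed $\lambda$, a change of metric acts like a change of
symbol. For smooth real $\psi$ put
\[
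\omega_\psi=\omega+i\partial\bar\partial\psi,\qquad
\Theta(\psi)=e^{-N\psi}\,\omega_\psi^n/\omega^n .
\]
When $\omega_\psi>0$, let $\mu_\psi$ and $T^\psi_a$ be the Liouville measure and
the Toeplitz operators of $he^{-\psi}$. Comparing sesquilinear forms,
\begin{equation}\label{change}
T_a^\psi=T_{\Theta(\psi)}^{-1}\,T_{a\,\Theta(\psi)} .
\end{equation}

Let $m$ be the number of $j$ with $\kappa_j\leq N^{n+4}$. For $v\in\bbC^m$ let
$\varphi_v=\sum v_j\varphi_j$, the sum being over these $j$. Put
$\delta=\exp(-\gamma(N^{n+4}))$, so that $\log(1/\delta)\asymp\log^2N$. After
enlarging the probability space we can write, for each $N$,
\[
\psi=\psi'+\delta\varphi_\eta ,
\]
where $\eta$ is a standard Gaussian vector in $\bbR^m$ independent of $\psi'$. Let
$F_\lambda(v)$ be the determinant of the Toeplitz operator, for the metric $h$,
with symbol
\[
(f-\lambda)\bigl(\Theta(\psi')+\delta\,d\Theta_{\psi'}(\varphi_v)\bigr),
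\]
where $d\Theta$ is extended complex linearly. This is a polynomial of degree at
most $d_N$, and it is independent of $\eta$.

Let $D$ be as in Proposition \ref{Pot}. Call $\lambda\in D$ {\em bad} in either
of two cases:
\begin{itemize}
\item $F_\lambda\not\equiv0$ and $F_\lambda$ has a zero within $\delta^{1/3}$ of
$\eta$;
\item $\mu\{|f-\lambda|\leq N^{-n-2}\}\geq N^{-2n-1}$.
\end{itemize}
By Fubini's theorem the second case covers an area at most $\pi N^{-3}$. Lemma
\ref{Tube} and the Borel-Cantelli lemma now show that almost surely, for large
$N$, the bad set has area at most $N^{-2}$ and $|\eta|\leq m$. Fix such an outcome
with $\omega_\psi>0$, and let $\lambda\in D$ not be bad. From here on, norms and
products of sections refer to $he^{-\psi}$. Constants may depend on $\psi$ but
not on $\lambda$.

We have $\norm{\varphi_v}_{C^2}\leq N^C|v|$. Taylor's formula therefore gives
\[
\Theta(\psi')+\delta\,d\Theta_{\psi'}(\varphi_{\eta+v})
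=\Theta(\psi)\,\bigl(1+r-\delta\,\calL'\varphi_v\bigr),
\]
where $r$ does not depend on $v$, $\calL'$ is linear, and
\[
\norm{r}_\infty\leq N^C\delta^2,\qquad
\norm{(\calL'-\calL)\varphi_v}_\infty\leq N^C\delta|v| .
\]
Here
$\calL g=Ng-n\,i\partial\bar\partial g\wedge\omega_\psi^{n-1}/\omega_\psi^n$ is
$N$ minus a positive multiple of the Laplacian of $\omega_\psi$. Thus
$\calL^{-1}$ is bounded on each Sobolev space, uniformly in $N$. By
(\ref{change}), $F_\lambda(\eta+v)$ is a non-zero constant times the determinant
of
\[
A(v)=T^\psi_{(f-\lambda)(1+r-\delta\calL'\varphi_v)} .
\]

We claim that for all $u,s\in\calH_N$
\begin{equation}\label{norming}
\norm{u\bar s}_\infty\leq N^C\sup_{|v|\leq1}
\Bigl|\int_X(f-\lambda)\,(\calL'\varphi_v)\,u\bar s\,d\mu_\psi\Bigr| .
\end{equation}
To see this let $\norm{u\bar s}_\infty=1$, and put $a=(f-\lambda)u\bar s$. By
Lemma \ref{Bern}, $\Lip(a)\leq CN$, and $|u\bar s|\geq1/2$ on a set of measure
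$cN^{-2n}$. Since $\lambda$ is not bad, $|a|\geq N^{-n-2}/2$ at some point. Let
$b\geq0$ be a standard bump function of integral one, supported in the ball of
radius $cN^{-n-3}$ about that point. Then $|\int ab\,d\mu_\psi|\geq N^{-n-2}/4$.
The $H^k$ norm of $\calL^{-1}b$ is $O(N^{(n+3)(k+2n)})$ for every $k$. Let
$\varphi_v$ be the part of $\calL^{-1}b$ with frequencies at most $N^{n+4}$. It
follows that $|v|\leq N^C$ and $\norm{\calL'\varphi_v-b}_{L^2}=O(N^{-\infty})$.
This proves (\ref{norming}).

Next, $F_\lambda\not\equiv0$. Indeed, choose $v_0$ so that $A(v_0)$ has maximal
rank, and suppose that it is singular. Take $u\neq0$ in its kernel and $s\neq0$
orthogonal to its range. By (\ref{norming}) there is $v$ with
$\inner{(A(v)-A(0))u}{s}\neq0$. Then $A(v_0+\epsilon v)$ has larger rank for
small $\epsilon\neq0$, a contradiction. As $\lambda$ is not bad, we conclude that
$A(v)$ is invertible for $|v|\leq\delta^{1/3}$.

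Put $B=T^\psi_f-\lambda I$. Suppose that $(B+T^\psi_g)u=0$, where
$\norm{g}_{L^2}\leq\delta^{3/2}$. For all $s$,
\[
|\inner{T^\psi_{(f-\lambda)r-g}\,u}{s}|\leq2\delta^{3/2}\norm{u\bar s}_\infty .
\]
By (\ref{norming}) and the argument for (\ref{dual}), there is $v$ with
$|v|\leq2N^C\delta^{1/2}$ such that
\[
T^\psi_{(f-\lambda)r-g}\,u=\delta\,T^\psi_{(f-\lambda)\calL'\varphi_v}\,u .
\]
Then $A(v)u=(B+T_g^\psi)u=0$, and so $u=0$. Hence Theorem \ref{Key} applies to
$B$, for the metric $he^{-\psi}$, with $\calG=L^2(X)$ and
$\tau=\frac32\log(1/\delta)$. It gives $\norm{B^{-1}}\leq\exp(C\sqrt N\log N)$.
Proposition \ref{Pot}(a) finishes the proof, as in \S\ref{PfI}. \qed

\section{Examples}

\subsection{The complex projective line}

Identify $\bbP^1$ with the sphere $x_1^2+x_2^2+x_3^2=\frac14$, as in
\cite[\S4.3]{BU}, and let $f_0=x_1+ix_2$. For the round metric $T_{f_0}^\N$ is a
multiple of a ladder operator. It is nilpotent, so $\nu_N$ is the point mass at
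the origin for every $N$. By contrast, $(f_0)_*\mu$ has density
\[
\frac1{\pi\sqrt{1/4-|z|^2}}\qquad\text{on the disc }|z|<1/2 .
\]
Let $\gamma(k)=k^{1/s}$ with $s>1$, and let $0<\epsilon<1$. Then
$\epsilon g_\gamma$ is the random function of the decay rate
$\gamma+\log(1/\epsilon)$. So the Gevrey symbol $f=f_0+\epsilon g_\gamma$ almost
surely obeys the Weyl law, with an error of exact order $N^{-(s-1)/(2s-1)}$.
Letting first $N\to\infty$ and then $\epsilon\to0$ produces the density above,
while the opposite order produces a point mass. By Theorem \ref{III} the
eigenvalues also fill the disc if we keep $f_0$ and deform the round metric at
random.

\subsection{The torus}

Let $X=\bbC/\bbZ^2$, quantized by theta functions as in \cite[\S4.2]{BU}. The
Toeplitz operator with symbol $e^{2\pi i(k_1x+k_2y)}$ is $e^{-\pi|k|^2/2N}W_k$,
where $W_k$ is the product of a cyclic shift and a unitary diagonal matrix. The
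Weyl quantization of \cite{CZ}, \cite{Vo} and the periodic twisted Toeplitz
matrices of \cite{TC} have, up to the choice of coordinates, the form
\[
\Op_N(f)=\sum_{k\in\bbZ^2}\hat f(k)\,e^{\pi i\vartheta k_1k_2/N}\,W_k,
\qquad\vartheta\in\{0,\pm1\}.
\]
For smooth $f$ we have $\Op_N(f)=T_f+O(1/N)$. Moreover, for $g\in\calG_\gamma$ we
have $T_g=\Op_N(g')$ with $\norm{g'}_{\calG_\gamma}\leq\norm{g}_{\calG_\gamma}$.
The argument of \S\ref{PfI} therefore applies with $\Op_N$ in the definitions of
the $g_i$ and of $F_\lambda$. So {\em Theorem \ref{I} holds for $\Op_N(f)$ when
$f_0$ is smooth}. In particular, almost every smooth symbol gives a sequence of
twisted Toeplitz matrices obeying the Weyl law. These matrices have rapidly
decaying diagonals but are not banded.

The Scottish flag symbol is $\cos2\pi x+i\cos2\pi y$. For the flat metric and $N$
divisible by four, its spectrum lies on the two diagonals of the square
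$[-1,1]+i[-1,1]$. This is a theorem of Becker and Oltman; see \cite{KO}. Theorem
\ref{III} shows that for almost every smooth metric the same symbol has
eigenvalues throughout the square.

\section{Final Remarks}

\subsection{The trace of the resolvent}

We return to the problem at the end of \cite[\S5.2]{BU}. The map
$z\mapsto(z-\lambda)^{-1}$ is continuous from $\bbC$ to
$L^p_{\rm loc}(\bbC_\lambda)$ for $1\leq p<2$. Hence the Weyl law implies
\[
\frac1{d_N}\tr\,(T_f^\N-\lambda I)^{-1}\longrightarrow
\int_X\frac{d\mu}{f-\lambda}\qquad\text{in }L^p_{\rm loc}(\bbC).
\]
Conversely, applying $\partial_{\bar\lambda}$ to this limit gives the Weyl law.
The formula of Borthwick and Uribe thus extends across the image of $f$ for
almost every smooth symbol. It does not extend when $h$ and $f$ are analytic and
the bracket is not identically zero.

\subsection{Analytic symbols on Riemann surfaces}

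With one degree of freedom, the obstruction of Theorem \ref{II} is the only one.

\begin{proposition}
Let $n=1$, and let $h$ and $f$ be real analytic. The Weyl law holds for $T_f^\N$
if and only if $\PB{\Re f}{\Im f}\equiv0$.
\end{proposition}

\begin{proof}
One direction is Theorem \ref{II}. If the bracket vanishes, then
$\norm{[T_f,T_f^*]}=O(N^{-2})$, by \cite{BMS}. Put $T_f$ in Schur triangular
form, and let $Y$ be its off-diagonal part. Henrici's inequality, \cite{He},
states that
\[
\norm{Y}_{HS}^2\leq\Bigl(\frac{d_N^3-d_N}{12}\Bigr)^{1/2}\norm{[T_f,T_f^*]}_{HS}.
\]
The right side is $O(1)$, because $d_N=O(N)$. Hence $\int z^a\bar z^b\,d\nu_N$
has the same limit as $d_N^{-1}\tr T_f^a(T_f^*)^b$. By (\ref{berg}) and
(\ref{hank}) this limit is $\int f^a\bar f^b\,d\mu$.
\end{proof}

\subsection{The second term}

It would be interesting to know whether $(N/K_N)(U-U_N)$ converges. One can
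optimize (\ref{var}), with $\chi=\log|z-\lambda|$, over $\phi$ with bounded
gradient. This suggests, for slowly growing $\gamma$, a limit proportional to the
optimal transport distance between the positive and negative parts of the measure
$\varpi\,\delta(f-\lambda)\,\mu$. We have not proved this.

\appendix

\section{Estimates for analytic metrics}

Here $h$ is real analytic and $K=K_N$. We regard $X$ as the diagonal of
$X\times\overline X$, and write $\Phi(x,\bar y)$ for the holomorphic extension of
the local potential. Near the diagonal,
\begin{equation}\label{diast}
\Phi(x)+\Phi(y)-2\Re\Phi(x,\bar y)\asymp d(x,y)^2 .
\end{equation}
By concavity and (\ref{KN}),
\begin{equation}\label{conc}
\gamma(k)\leq Kk/N\ \text{ for }k\geq K,\qquad
\gamma(k)\geq Kk/N\ \text{ for }k\leq K .
\end{equation}

\bigskip\noindent{\em Proof of Proposition \ref{Rich}(c).}

\smallskip
Let $u,x,a$ satisfy (\ref{tame}), and let $q=u\bar s$ with $q(x)\neq0$. Define $r$
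by $Nr^2=\gamma(K)+a$, so that $Nr\geq K$. It is enough to prove
\begin{equation}\label{goal}
|q(x)|\leq e^{CKr}\norm{q}_*,
\end{equation}
because $CKr=C\sqrt{\gamma(K)(\gamma(K)+a)}\leq C'\gamma(K)+a/M$. If $r\geq1$,
then $\gamma(N)\leq\gamma(Nr)\leq Kr$, and (\ref{goal}) follows from part (b). So
assume $r\leq1$.

Let $x_1$ maximize $|q|\,e^{-Nd(x,\cdot)^2}$, and put $r_1=d(x,x_1)$. Rescale $u$
and $s$ so that $|u(x)|=|q(x_1)|=1$. Then
\begin{equation}\label{qb}
|q(x)|\leq e^{-Nr_1^2},\qquad|q|\leq e^{Nd(x,\cdot)^2}.
\end{equation}
We first bound $s$. By (\ref{tame}), the function
$v=Nr^2+2MNd(x,\cdot)^2-\log|u|$ is non-negative. Given $y\in X$, put
$t=r^2+d(x,y)^2$. By (\ref{harn}), and (\ref{sub}) at $x$,
\[
-P_t\log|u|\,(y)\leq P_tv(y)\leq CP_{2t}v(x)\leq CNt .
\]
Hence, by (\ref{sub}) and (\ref{qb}),
\[
\log|s(y)|\leq P_t\log|q|\,(y)-P_t\log|u|\,(y)+CNt\leq CNt .
\]
So both $|u|$ and $|s|$ are bounded by $\exp CN(r^2+d(x,\cdot)^2)$.

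Put $\varrho=r+r_1$ and $m=\lceil N\varrho^2\rceil\leq2N\varrho^2$. In a local
frame, $q$ has the holomorphic extension
$u(y')\overline{s(y'')}e^{-N\Phi(y',\bar y'')}$. By (\ref{diast}) this is bounded
by $\exp C(m+Nd(x_1,y)^2)$ on the complex ball of radius $c\varrho$ about any
$y\in X$. The coefficients of $\Delta$ are analytic, so Cauchy's estimates on $m$
nested balls give
\begin{equation}\label{cauchy}
|\Delta^mq(y)|\leq(Cm/\varrho)^{2m}\,e^{CNd(x_1,y)^2}.
\end{equation}

Now let $t=\epsilon/N$, with $\epsilon$ a small constant, and put
\[
F(k)=e^{-tk^2}\sum_{j<m}\frac{(tk^2)^j}{j!},\qquad\text{so that}\quad
0\leq F(k)\leq\min\bigl(1,2^me^{-tk^2/2}\bigr).
\]
Taylor's formula for the heat semigroup reads
\[
q-F(\sqrt{-\Delta})\,q=\int_0^t\frac{\theta^{m-1}}{(m-1)!}\,
P_\theta(-\Delta)^mq\,d\theta .
\]
By (\ref{cauchy}) and (\ref{gauss}), for small $\epsilon$ the right side at $x_1$
is at most $(Ctm/\varrho^2)^m\leq(2C\epsilon)^m\leq1/2$ in modulus. Therefore
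\[
\frac12\leq|F(\sqrt{-\Delta})q(x_1)|\leq\norm{q}_*
\Bigl(\sum_jF(\kappa_j)^2e^{2\gamma(\kappa_j)}\varphi_j(x_1)^2\Bigr)^{1/2}.
\]
Let $A\geq1$ be a large constant. For $k\leq AN\varrho$, (\ref{conc}) gives
$F(k)e^{\gamma(k)}\leq e^{AK\varrho}$. For $k\geq AN\varrho$ we have
$\gamma(k)\leq k^2/(AN)$ and $m\leq2k^2/(A^2N)$, so
$F(k)e^{\gamma(k)}\leq e^{-tk^2/4}$. It follows that
$1\leq CN^ne^{AK\varrho}\norm{q}_*$. With (\ref{qb}),
\[
|q(x)|\leq CN^n\exp\bigl(AKr+AKr_1-Nr_1^2\bigr)\,\norm{q}_* .
\]
Finally $AKr_1-Nr_1^2\leq A^2\gamma(K)$ and $\log N\leq\gamma(K)\leq Kr$. This
proves (\ref{goal}). \qed

\bigskip\noindent{\em Proof of Proposition \ref{Def}.}

\smallskip
We use the following theorem of Deleporte, \cite{Del}, and of Rouby, Sj\"ostrand
and V\~u Ng\d{o}c, \cite{RSV}. Up to an error of pointwise norm $O(e^{-cN})$, the
kernel of $\Pi_N$ vanishes outside a fixed neighborhood of the diagonal, and in
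that neighborhood it is given in local frames by
\begin{equation}\label{anberg}
N^ne^{N\Phi(x,\bar y)}a_N(x,\bar y),
\end{equation}
with $a_N$ holomorphic and uniformly bounded. In particular the norm of the
kernel is at most $CN^ne^{-cNd(x,y)^2}$. By Schur's test, the norm of $\Pi_N$
with respect to $\norm{\cdot}_t$ is at most
\begin{equation}\label{pit}
Ce^{CNt^2}\leq Ce^{C\epsilon_0^2\gamma(K)}.
\end{equation}

Let $f'$ be the part of $f$ with frequencies $\kappa_j\leq K$. Then
$\norm{f-f'}_{C^1}\leq Ce^{-c\gamma(K)}$. If $\epsilon_0$ is small, (\ref{pit})
shows that $T_f-T_{f'}$ is $O(N^{-\infty})$ with respect to $\norm{\cdot}_t$.

The $\varphi_j$ extend holomorphically to a fixed neighborhood of the diagonal.
There they are bounded, with their first two derivatives, by
$C(1+\kappa_j)^Ce^{C\kappa_jd(x,y)}$. Indeed, $e^{\kappa_jr}\varphi_j(x)$ is
harmonic on $X\times\bbR_r$, so analytic elliptic regularity gives an extension
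bounded by $Ce^{C\kappa_j}\norm{\varphi_j}_\infty$. The stated bound then follows
from the two-constants theorem and Cauchy's estimates. By (\ref{conc}), the
extension $f'(x,\bar y)$ is therefore bounded in $C^2$, uniformly in $N$, on the
set $d(x,y)\leq\epsilon_1K/N$, for some $\epsilon_1>0$. We take $\epsilon_0$ much
smaller than $\epsilon_1$.

Put $\Phi_t=\Phi+t\phi$. Define $\theta_t(x)\in\overline X$, near $\bar x$, by
\[
(\partial_x\Phi)(x,\theta_t(x))=\partial_x\Phi_t(x).
\]
This equation does not depend on the local frame. By the implicit function
theorem $\theta_t(x)$ is smooth in $(t,x)$, and its components are
$\bar x^k+t\,\Phi^{j\bar k}\partial_j\phi+O(t^2)$. Hence
$p(x):=f'(x,\theta_t(x))$ is uniformly Lipschitz, and
$p=f_t+O(t^2+N^{-\infty})$. It remains to show that
\begin{equation}\label{last}
\norm{T_{f'}u-pu}_t\leq CN^{-1/2}\norm{u}_t .
\end{equation}

Fix $x$ and a small $r_0$. Since $t\leq C\epsilon_0$, errors of size $e^{-cN}$
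remain exponentially small in the metric $he^{-t\phi}$, provided $\epsilon_0$ is
small. The value of $T_{f'}u-pu$ at $x$ is that of $\Pi_N((f'-p(x))u)$. By
(\ref{anberg}), up to such an error it is a constant times
\[
N^n\int e^{N(\Phi(x,\theta)-\Phi(y,\theta))}\,a_N(x,\theta)\,
\bigl(f'(y,\theta)-p(x)\bigr)\,u(y)\,
\det(\partial_y\partial_\theta\Phi)\,dy\wedge d\theta ,
\]
integrated over the contour $\theta=\bar y$, $|y-x|\leq r_0$. The integrand is a
holomorphic form of top degree, hence closed. Move the contour to
$\theta=\theta_t(y)$ through the contours $\theta=\theta_{t'}(y)$,
$0\leq t'\leq t$. By (\ref{diast}), the boundary term in Stokes' formula is again
exponentially small.

On the new contour, measure $u(y)$ and the result at $x$ in the metric
$he^{-t\phi}$. The modulus of the exponential factor becomes $e^{NE_t(x,y)}$,
where
\[
E_t(x,y)=\Re\bigl(\Phi(x,\theta_t(y))-\Phi(y,\theta_t(y))\bigr)
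-\tfrac12\Phi_t(x)+\tfrac12\Phi_t(y).
\]
By the definition of $\theta_t$, both $E_t$ and $d_xE_t$ vanish at $x=y$. Also
$E_t-E_0=O(t)$ in $C^2$. So (\ref{diast}) gives $E_t\leq-c|x-y|^2$. The amplitude
contains the factor $p(y)-p(x)=O(|x-y|)$. We are left with a kernel bounded by
$CN^nd(x,y)\,e^{-cNd(x,y)^2}$, and Schur's test gives (\ref{last}). \qed

\end{document}
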